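\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage{amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}
\title[Fragmentation of Repulsive Condensates]{Instantaneous Fragmentation of Repulsive Condensates in Energy-supercritical Quantum Many-body Dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

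\begin{abstract}
We prove that propagation of chaos can fail for repulsive bosons of finite energy as soon as the limiting NLS is energy-supercritical. For $m$-body repulsion in $\R^3$ with $m\geq4$ and a small scaling exponent, we construct smooth, exactly factorized states $\phi_N^{\otimes N}$, with $\phi_N$ convergent in the energy space, whose one-particle density matrix has a second macroscopic eigenvalue at every small positive time. This eigenvalue is of exact order $t^\kappa$ for some $\kappa>0$. The possible limits of $\phi_N$ are dense in the unit sphere of the energy space. For three-body repulsion the same happens with convergence in $H^s$ for all $s<1$ and energy per particle $O(\log N)$. The fragmentation is caused by quantum fluctuations. We compare the $N$-body dynamics, through its de Finetti measure, with a randomly kicked Hartree flow, and follow the fluctuations from size $N^{-1/2}$ to size one along an unstable self-similar solution.
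\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The defocusing nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{NLS}
i\partial_t\phi=-\Delta\phi+b_0|\phi|^{2m-2}\phi\quad\text{in }\R\times\R^3
\end{equation}
is the expected mean-field limit of the bosonic $N$-body equation $i\partial_t\psi_N=H_N\psi_N$ with $m$-body repulsion,
\begin{equation}\label{HN}
H_N=\sum_{j=1}^N(-\Delta_{x_j})+\frac1{N^{m-1}}\sum_{i_1<\dots<i_m}V_N(x_{i_1},\dots,x_{i_m}),
\end{equation}
where
\[
V_N(x_1,\dots,x_m)=N^{3(m-1)\beta}V\big(N^\beta(x_1-x_2),\dots,N^\beta(x_1-x_m)\big).
\]
Throughout, $V\in C_c^\infty(\R^{3(m-1)})$ is nonnegative, $V_N$ is symmetric in its $m$ arguments, and $b_0=\frac1{(m-1)!}\int V>0$. Let $\gamma_N^{(1)}=\Tr_{2,\dots,N}|\psi_N\rangle\langle\psi_N|$ be the one-particle marginal density.

Propagation of chaos in the energy space is the following statement: if the energy per particle is bounded and $\gamma_N^{(1)}(0)$ converges to a rank one projection, then so does $\gamma_N^{(1)}(t)$. Erd\H{o}s, Schlein, and Yau \cite{ESY} proved it for $m=2$. X.~Chen and Holmer \cite{CH} proved it in the energy-critical case $m=3$, on $\mathbb T^3$ and for $\beta<\frac19$. For every $m$ the Hamiltonian is nonnegative and controls the kinetic energy, so one may ask whether repulsion and finite energy always keep a condensate intact. We show that they do not, for any $m\geq4$.

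Set
\[
p=2m-1,\qquad a=\frac1{m-1},\qquad s_c=\frac32-a,
\]
so that \eqref{NLS} is $\dot H^{s_c}$-critical. We write $n_1^N(t)\geq n_2^N(t)\geq\cdots$ for the eigenvalues of $\gamma_N^{(1)}(t)$.

\begin{theorem}\label{Thm:Main}
Let $m\geq3$ and $0<\beta\leq\frac1{800m}$. There are $\delta,\kappa>0$ and $c_*\in\mathbb C\setminus\{0\}$, depending only on $m$, $\beta$, and $b_0$, with the following property. Let $\phi_0$ be compactly supported and smooth away from the origin, with $\|\phi_0\|_{L^2}=1$ and
\begin{equation}\label{datum}
\phi_0(x)=c_*|x|^{-a-i/\delta}\quad\text{near }x=0.
\end{equation}
Then there are $T,C>0$ and $L^2$-normalized $\phi_N\in C_c^\infty(\R^3)$ such that $\psi_N(t)=e^{-itH_N}\phi_N^{\otimes N}$ has the following properties.

(a) $\phi_N\to\phi_0$ in $H^s$ for every $0\leq s<s_c$.

(b) If $m\geq4$, the energy per particle converges:
\[
\lim_{N\to\infty}\frac1N\br{\psi_N(0),H_N\psi_N(0)}=\int|\nabla\phi_0|^2+\frac{b_0}m\int|\phi_0|^{2m}<\infty.
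\]
If $m=3$, the energy per particle is $O(\log N)$.

(c) For every $t\in(0,T]$,
\begin{equation}\label{frag}
C^{-1}t^\kappa\leq\liminf_{N\to\infty}n_2^N(t)\leq\limsup_{N\to\infty}\big(1-n_1^N(t)\big)\leq Ct^\kappa.
\end{equation}
\end{theorem}

\begin{corollary}\label{Cor}
Let $m\geq4$ and $0<\beta\leq\frac1{800m}$. For a dense set of $L^2$-normalized $\phi_0\in H^1\cap L^{2m}$, there are product states of bounded energy per particle with $\gamma_N^{(1)}(0)\to|\phi_0\rangle\langle\phi_0|$ in trace norm and
\[
\liminf_{N\to\infty}\ \inf_{\|\chi\|_{L^2}=1}\Tr\Big|\gamma_N^{(1)}(t)-|\chi\rangle\langle\chi|\Big|>0
\]
for all sufficiently small $t>0$.
\end{corollary}

Only the density needs comment. For $m\geq4$ and $s<s_c$ close to $s_c$, the space $H^s$ embeds densely in $H^1\cap L^{2m}$, and $C_c^\infty(\R^3\setminus\{0\})$ is dense in $H^s$. The function \eqref{datum}, cut off at radius $r$, has $H^s$ norm $O(r^{s_c-s})$. We add it to a smooth function and adjust the amplitude of the latter to normalize the sum.

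A gas whose marginal density has several eigenvalues of order one is called a fragmented condensate. No single wave function describes it, so Corollary \ref{Cor} rules out every one-body effective equation, including the $N$-dependent Hartree equation and any selection among weak solutions of \eqref{NLS}. The initial states have no correlations at all. The mixture is created by the evolution.

We point out the limits of the result. It concerns $\R^3$ and small $\beta$, the regime closest to the Hartree limit, and we have not optimized the range of $\beta$. The functions $\phi_N$ depend on $N$, as the hypotheses of \cite{ESY,CH} allow, and they are specially chosen. We do not know whether \eqref{frag} holds for $\phi_0^{\otimes N}$ itself.

The heuristics is as follows. A product state carries quantum fluctuations of size $N^{-1/2}$ in every mode. Near a solution with instability rate $\lambda$ they become macroscopic after a time $\sim\lambda^{-1}\log N$, which is normally invisible in the limit $N\to\infty$ at fixed $t$. But the natural clock of a self-similar solution is $\log t$. If such a solution is unstable, the whole amplification fits between a time $t_N$, which is a small negative power of $N$, and a time of order one. Self-similar solutions have locally finite energy when $s_c>1$, that is, when $m\geq4$.

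Let us place this in the literature. After \cite{ESY}, the uniqueness part of the hierarchy method was simplified in \cite{KM,CHPS}. T.~Chen and Pavlovi\'c \cite{CP} treated three-body interactions in one and two dimensions. On $\R^3$, the quintic NLS was derived for regular data by Nam and Salzmann \cite{NS} when $\beta<\frac16$, and by Triay and Visconti \cite{TV} in the Gross--Pitaevskii scaling. X.~Chen, Holmer, and Shen \cite{CHS} recently proved unconditional uniqueness for the energy-critical hierarchy. Above the energy-critical exponent, uniqueness is known at regularity $H^{s_c}$ for cubic and quintic equations \cite{CSZ}, and smooth solutions of defocusing NLS can blow up \cite{MRRS,BCGS}. These supercritical results concern the limiting equations. We know of no earlier example in which a repulsive condensate of bounded energy per particle fragments at a fixed time in the limit \eqref{HN}.

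The depletion of an unstable condensate is familiar in physics \cite{CD}, and Han-Kwan and Nguyen \cite{HN} proved that instabilities spoil classical mean-field limits at times of order $\log N$. Eyink and Drivas \cite{ED} argued that a quantum particle in a rough potential can stay random in the classical limit. Theorem \ref{Thm:Main} is a many-body instance of that phenomenon, without an external potential.

There are three difficulties. First, Gr\"onwall estimates for the number of excited particles give only upper bounds, at a rate unrelated to the true one. Second, Bogoliubov theory describes $o(N)$ excited particles, while we must reach a positive fraction of $N$ with an interaction that tends to a delta function. Third, the Hartree equation differs from \eqref{NLS} by much more than $N^{-1/2}$, and this difference is amplified too.

\subsection{Outline of the Paper}

In \S\ref{sec:profile} we construct the unstable self-similar solution. The use of such solutions, and their localization, comes from the nonuniqueness program of Jia and \v Sver\'ak \cite{JS}; see also \cite{GHLL}. Treating the scaling term as a perturbation of a steady instability is an idea of Vishik \cite{V}, also used in \cite{ABC}. Our steady instability is the transverse instability of the dark soliton \cite{KT,RT}.

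In \S\ref{sec:Hartree} we choose $\phi_N$ so that its Hartree evolution stays near the self-similar solution. This removes the third difficulty.

In \S\ref{sec:quantum} we prove two general results on the $N$-body dynamics. Theorem \ref{Thm:Path} represents it by a random Hartree trajectory with jumps of total size slightly above $N^{-1/2}$. This trajectory is a function on $\R^3$, so nonlinear Sobolev estimates apply to it even at macroscopic depletion. Proposition \ref{Prop:Linear} computes the law of linear observables, in the spirit of the central limit theorem of \cite{BKS}.

In \S\ref{sec:amplification} we combine the two. The bound on the jumps exceeds the fluctuations we want to follow, so the random trajectory alone gives no lower bound. We therefore stop halfway, when the fluctuations have size about $N^{-1/4}$. At that time they are still Gaussian, and they already dominate all later jumps. Appendix \ref{app} contains the ODE analysis of the profile.

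Inner products are linear in the second argument, $\br y=(1+|y|^2)^{1/2}$, and $O(N^{-\infty})$ means $O(N^{-k})$ for every $k$. We fix $\sigma=\frac74$ and $f(z)=b_0|z|^{p-1}z$. Linearized operators are real-linear, and spectral statements refer to their complexifications.

\section{An Unstable Self-similar Solution}\label{sec:profile}

For $\delta>0$ put $\zeta=a+i/\delta$ and introduce the similarity variables
\begin{equation}\label{sim}
L=\sqrt{2\delta t}=e^{\delta\tau},\qquad u(t,x)=L^{-\zeta}v(\tau,x/L).
\end{equation}
We call $v$ the profile of $u$. Note that $\|u\|_{\dot H^s}=L^{s_c-s}\|v\|_{\dot H^s}$. Equation \eqref{NLS} becomes
\begin{equation}\label{simNLS}
\partial_\tau v=\cA_\delta v-if(v),\qquad \cA_\delta=i(\Delta+1)+\delta(a+y\cdot\nabla).
\end{equation}
Let $\cW$ be the space of $B\in C^2(\R^3)$ with finite norm
\[
\|B\|_\cW=\sup_y\big(\br y^a|B|+\br y^{1+a}|\nabla B|+\br y^{1-a}|\nabla^2B|\big).
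\]
Since $a(p-1)=2$ and $a\leq\frac12$, the Leibniz rule gives
\begin{equation}\label{products}
|\partial^\alpha(B_1\cdots B_{p-1})|\lesssim\br y^{-2},\qquad|\partial^\alpha(B_1\cdots B_p)|\lesssim\br y^{-2-a}\qquad(|\alpha|\leq2)
\end{equation}
for $B_i$ bounded in $\cW$.

\begin{theorem}\label{Thm:Profile}
There is $\lambda_0>0$ such that, for every small $\delta>0$, \eqref{simNLS} has a stationary solution $Q\in\cW$ with the following properties.

(i) For some $c_*\neq0$, $\tilde Q=Q-c_*|y|^{-\zeta}$ belongs to $H^s$ for all $0\leq s<s_c$.

(ii) Let $S(\tau)$ be the group generated by $\cA_\delta-iDf(Q)$. There are $\lambda\geq\lambda_0/2$, an integer $j\geq0$, exponents $\delta(a+\frac14)<\eta_-<\eta<\eta_+<\delta(a+\frac12)$, and a finite rank projection $P_u=1-P_s$ on $L^2$ with range $X_u\subset H^\sigma$, commuting with $S$, such that for $\tau\geq0$
\begin{gather}
\|S(\tau)P_s\|\lesssim e^{\eta_-\tau},\qquad\|S(-\tau)P_u\|\lesssim e^{-\eta_+\tau},\label{dich}\\
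\|S(\tau)\|\sim\|S(\tau)P_u\|\sim\Gamma(\tau):=(1+\tau)^je^{\lambda\tau}.\label{growth}
\end{gather}
These bounds hold both on $L^2$ and on $H^\sigma$.
\end{theorem}

Multiplying $Q$ by a constant, we may assume $b_0=1$ in the proof. For $A\in(0,1)$ and $\delta\geq0$, let $Q_\delta(r)$ solve the radial stationary equation
\begin{equation}\label{ODE}
Q''+\frac2rQ'+Q-f(Q)=i\delta(aQ+rQ'),\qquad Q(0)=A,\quad Q'(0)=0.
\end{equation}
The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{Lem:ODE}
Fix $A\in(0,1)$. For small $\delta\geq0$, $Q_\delta$ is global and $|Q_\delta|\lesssim\br r^{-a}$ uniformly in $\delta$. As $\delta\to0$, $Q_\delta\to Q_0$ locally uniformly. The function $Q_0$ is real, with $|Q_0|\leq A$ and $|Q_0'|\leq1$. For small $\delta>0$, $Q_\delta$ lies in $\cW$ and satisfies Theorem \ref{Thm:Profile}(i).
\end{lemma}

We write $\cB_\delta=-iDf(Q_\delta)$.

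\subsection{Instability at $\delta=0$}

\begin{lemma}\label{Lem:Snake}
For some $A\in(0,1)$, $\cA_0+\cB_0$ has an eigenvalue $\lambda_0>0$ on $L^2$.
\end{lemma}

\begin{proof}
Put $H=-\Delta-1+Q_0^{p-1}$ and $W=(p-1)Q_0^{p-1}\geq0$. For $w=w_1+iw_2$ and $z>0$, the eigenvalue equation reads $zw_1=Hw_2$, $zw_2=-(H+W)w_1$. On real $L^2$, consider
\[
K_A(z)=-W^{1/2}H(H^2+z^2)^{-1}W^{1/2}.
\]
If $K_A(z)e=e\neq0$, then
\[
w_1=-H(H^2+z^2)^{-1}W^{1/2}e,\qquad w_2=-z(H^2+z^2)^{-1}W^{1/2}e
\]
satisfy $W^{1/2}w_1=e$ and solve the eigenvalue equation. The operator $K_A(z)$ is self-adjoint, and compact because $W$ vanishes at infinity. It is norm continuous in $z$ and tends to zero as $z\to\infty$. So it suffices to find $A$ and $z$ with $\sup\operatorname{spec}K_A(z)>1$.

For $A>\frac12$ let $R_A$ be the first radius where $Q_0=\frac12$. On $[0,R_A]$ we have $(r^2Q_0')'\leq0$, so $Q_0$ decreases. Since the constant $1$ solves the equation, $R_A\to\infty$ as $A\to1$. Along a sequence, $Q_0(R_A+\cdot)$ converges locally uniformly to a solution of $\Theta''+\Theta-\Theta^p=0$ with $\Theta(0)=\frac12$. It is monotone on $(-\infty,0]$ with values in $[\frac12,1]$. Hence $\Theta(-\infty)=1$, and $\Theta$ is the heteroclinic orbit from $1$ to $-1$.

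After translation by $(R_A,0,0)$, the potentials in $H$ and $W$ converge boundedly and pointwise. Thus $K_A(z)$ converges strongly to the operator $K_\infty(z)$ obtained by replacing $Q_0$ with $\Theta(y_1)$. It remains to find a unit vector $e$ with $\br{e,K_\infty(z)e}>1$.

The potential of $-\partial_{y_1}^2-1+\Theta^{p-1}$ is negative and vanishes at infinity. So this operator has a simple lowest eigenvalue $-E_0<0$, with a positive normalized eigenfunction $e_0$, and a spectral gap $g>0$ above it. Let $2z<\min(E_0,g/2)$. Take $e=e_0(y_1)e_1(y_2,y_3)$, where $e_1$ is real, normalized, and has Fourier support in $E_0-2z\leq|\xi|^2\leq E_0-z$. Split $W^{1/2}e_0$ into its component along $e_0$ and the remainder. The corresponding parts of $W^{1/2}e$ have spectral support for $H$ in $[-2z,-z]$ and in $[g/2,\infty)$. Therefore
\[
\br{e,K_\infty(z)e}\geq\frac2{5z}\br{e_0,W^{1/2}e_0}^2-\frac{2(p-1)}g,
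\]
which exceeds $1$ for small $z$.
\end{proof}

\subsection{Instability for Small $\delta$}

Fix $A$ from Lemma \ref{Lem:Snake}. The free group is explicit:
\begin{equation}\label{free}
(e^{\tau\cA_\delta}v)(y)=e^{(a\delta+i)\tau}(e^{it'\Delta}v)(e^{\delta\tau}y),\qquad t'=\int_0^\tau e^{2\delta s}ds.
\end{equation}
For $\tau\geq0$ it is a contraction on $L^2$, and its norm on $H^\sigma$ is at most $e^{\delta(\sigma-s_c)\tau}=e^{\delta(a+1/4)\tau}$. For $\re z>0$ define on $L^2$
\[
F_\delta(z)=\br y\cB_\delta\int_0^\infty e^{-z\tau}\br y^{-1/2}e^{\tau\cA_\delta}\br y^{-1/2}d\tau.
\]
Then $z$ is an eigenvalue of $\cA_\delta+\cB_\delta$ if and only if $1-F_\delta(z)$ has a kernel.

For $\tau>0$ the operator \eqref{free} has a bounded integral kernel, jointly continuous in the space variables and in $\delta\geq0$. Approximating the weights by compactly supported ones, we see that the integrand is compact and norm continuous in $\delta$. Also $\br y\cB_\delta\to\br y\cB_0$ uniformly, by Lemma \ref{Lem:ODE}. Hence $F_\delta$ is an analytic family of compact operators, and $F_\delta\to F_0$ locally uniformly in norm.

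Since $F_0(z)\to0$ as $z\to+\infty$, the analytic Fredholm theorem gives a circle around $\lambda_0$, of radius less than $\lambda_0/2$, on which $1-F_0$ is invertible. On this circle $(1-F_\delta)^{-1}$ is uniformly bounded for small $\delta$. If $1-F_\delta$ were invertible in the whole disc along a sequence $\delta\to0$, the maximum principle would bound $(1-F_\delta(\lambda_0))^{-1}$ uniformly, and $1-F_0(\lambda_0)$ would be invertible. Thus, for every small $\delta$, $\cA_\delta+\cB_\delta$ has an eigenvalue with real part at least $\lambda_0/2$.

\subsection{Concluding the Proof of Theorem \ref{Thm:Profile}}

Fix a small $\delta>0$, put $Q=Q_\delta$, and let $s\in\{0,\sigma\}$. The local smoothing estimate for $e^{it\Delta}$ \cite{CS} and \eqref{free} give
\begin{equation}\label{smoothing}
\|\br y^{-1}e^{\tau\cA_\delta}v\|_{L^2([0,1];H^{s+1/2})}\lesssim\|v\|_{H^s}.
\end{equation}
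By \eqref{products}, $\br y^2\cB_\delta\in W^{2,\infty}$. In particular $\cB_\delta$ is bounded on $H^s$, so \eqref{smoothing} also holds for $S(\tau)$, by Duhamel's formula.

Let $M=S(1)$. Then
\[
M-e^{\cA_\delta}=\int_0^1S(1-\tau)\br y^{-1}\big(\br y^2\cB_\delta\big)\br y^{-1}e^{\tau\cA_\delta}d\tau
\]
is compact on $H^s$. Indeed, $\br y^{-1}:H^{s+1/4}\to H^s$ is compact, so the set $\{S(\tau)\br y^{-1}v:0\leq\tau\leq1,\ \|v\|_{H^{s+1/4}}\leq1\}$ is precompact. By \eqref{smoothing} and $s+\frac14\leq2$, the integral maps the unit ball into a multiple of the closed convex hull of this set.

Consequently, for $|z|>e^{\delta(a+1/4)}$, each $(z-M)^k$ is Fredholm of index zero on both $L^2$ and $H^\sigma$, and the spectrum of $M$ in this region is discrete. Passing from $H^\sigma$ to $L^2$ can only enlarge the kernel and, by density, only shrink the cokernel. So the generalized eigenspaces are the same in both spaces. Choose $\eta_-<\eta<\eta_+$ in the stated range so that $M$ has no spectrum in $e^{\eta_-}\leq|z|\leq e^{\eta_+}$, and let $P_u$ be the Riesz projection for $|z|>e^\eta$. This gives \eqref{dich}. The Jordan form of $S(\tau)$ on $X_u$ gives \eqref{growth}, with $\lambda\geq\lambda_0/2$. \qed

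\section{Hartree Dynamics near the Self-similar Solution}\label{sec:Hartree}

From now on we fix $\delta\leq\beta\lambda_0/9$ as in Theorem \ref{Thm:Profile} and set
\[
\kappa=s_c+\lambda/\delta.
\]
Note that $\delta\leq2\beta\lambda/9$. Implicit constants may depend on $m,\beta,V,\delta,\phi_0$, but not on $N$ or on time. We assume that $N$ is large.

Put $c_N=\binom NmN^{-m}$. The Hartree equation associated with \eqref{HN} is
\begin{equation}\label{Hartree}
i\partial_tu=-\Delta u+mc_N\bar V_uu,\qquad\bar V_u(x)=\int V_N(x,x_2,\dots,x_m)\prod_{i=2}^m|u(x_i)|^2dx_i.
\end{equation}
As $V_N$ is smooth with bounded derivatives, it has a global flow $\Phi_t$ on $L^2$ which conserves mass and preserves every $H^n$. In similarity variables it is \eqref{simNLS} with $f$ replaced by
\[
f_N(v)(y)=mc_Nv(y)\int V(z_2,\dots,z_m)\prod_{i=2}^m|v(y-hz_i)|^2dz_i,\qquad h=\frac{N^{-\beta}}L.
\]
Here $mc_N\int V=b_0+O(N^{-1})$.

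An $L^2$ fluctuation of size $N^{-1/2}$ has a profile of size $N^{-1/2}L^{-s_c}$. This dictates the starting time. We define $\tau_N<0$ and $\varepsilon_N$ by
\begin{equation}\label{tauN}
\varepsilon_N=N^{-1/2}e^{-\delta s_c\tau_N},\qquad\varepsilon_N\Gamma(-\tau_N)=1,
\end{equation}
and let $t_N$ be the corresponding physical time. Then $\tau_N\to-\infty$, $t_N\to0$, and $e^{\lambda\tau_N}\geq N^{-1/2}$. Hence, for $\tau_N\leq\tau\leq0$,
\begin{equation}\label{scales}
L\geq N^{-\beta/9},\qquad h\leq L^8,\qquad\varepsilon_N\Gamma(\tau-\tau_N)=\Big(\frac{1+\tau-\tau_N}{1-\tau_N}\Big)^je^{\lambda\tau}\leq e^{\lambda\tau}.
\end{equation}

\begin{theorem}\label{Thm:Hartree}
There are $\tau_0<0$ and normalized solutions $u_N$ of \eqref{Hartree} with the following properties.

(i) The functions $\phi_N=u_N(t_N)\in C_c^\infty$ satisfy (a) and (b) of Theorem \ref{Thm:Main}, and
\begin{equation}\label{moments}
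\|x^\alpha\partial^{\alpha'}\phi_N\|_{L^2}\lesssim_{\alpha,\alpha'}N^{3m\beta(|\alpha|+|\alpha'|)}.
\end{equation}

(ii) The profile $U_N$ of $u_N$ is bounded in $\cW+H^\sigma$ on $[\tau_N,\tau_0]$.

(iii) The propagator $S_N$ of the Hartree equation linearized at $U_N$ satisfies, on $L^2$ and on $H^\sigma$,
\begin{equation}\label{SN}
\|S_N(\tau,\tau')-S(\tau-\tau')\|\lesssim e^{a\delta\tau/8}\,\Gamma(\tau-\tau'),\qquad\tau_N\leq\tau'\leq\tau\leq\tau_0.
\end{equation}
\end{theorem}

\subsection{The Approximate Solution}

The function $g=c_*|x|^{-\zeta}-\phi_0$ is smooth and vanishes near the origin. Its profile $G$ is supported in $|y|\gtrsim1/L$, and $|\partial^\alpha G|\lesssim|y|^{-a-|\alpha|}$. Thus $B=Q-G$ is bounded in $\cW$. It is the profile of
\begin{equation}\label{uapp}
\phi_0+L^{-\zeta}\tilde Q(\cdot/L),
\end{equation}
which tends to $\phi_0$ in $H^s$, $s<s_c$, as $L\to0$. In particular $\|B\|_{L^2}\lesssim L^{-s_c}$. We have
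\[
\partial_\tau B-\cA_\delta B+if(B)=i\big(\Delta G+f(Q-G)-f(Q)\big)=:\mathcal E.
\]
The right side is supported in $|y|\gtrsim1/L$, so \eqref{products} gives $\|\mathcal E\|_{H^2}\lesssim L^{a+1/2}$.

We mollify \eqref{uapp} at scale $N^{-\beta}$ and cut it off at radius $N^{4\beta}$. The resulting profile is
\[
B_N=\chi_R\,(\vartheta_h*B),\qquad R=N^{4\beta}/L,
\]
where $\vartheta_h$ is a compactly supported mollifier, $\chi_R=\chi(\cdot/R)$, and $\chi\in C_c^\infty$ equals $1$ on the unit ball. It is bounded in $\cW$. Both operations are independent of time in the physical variables, so the residual $\mathcal E_N=\partial_\tau B_N-\cA_\delta B_N+if_N(B_N)$ equals
\[
\chi_R\vartheta_h*\mathcal E+i\big(f_N(B_N)-\chi_R\vartheta_h*f(B)\big)-i[\Delta,\chi_R]\vartheta_h*B.
\]
By \eqref{products}, the middle term is $O(1)$ in $H^2$ and $O(h+R^{-1/2}+N^{-1})=O(h)$ in $L^2$. So it is $O(h^{1/8})$ in $H^\sigma$. The last term is $O(R^{-1}h^{-3}L^{-s_c})=O(h)$ in $H^2$. With \eqref{scales}, we obtain
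\begin{equation}\label{residual}
\|\mathcal E_N\|_{H^\sigma}\lesssim L^{a+1/2}.
\end{equation}

\begin{lemma}\label{Lem:Step}
Let $\tau_N\leq\tau'\leq\tau\leq\min(\tau'+1,0)$, and suppose $\|v\|_{H^\sigma}\lesssim L^{a/8}$ on $[\tau',\tau]$. The propagator from $\tau'$ to $\tau$ of $\cA_\delta-iDf_N(B_N+v)$ differs from $S(\tau-\tau')$ by $O(L^{a/8})$, on $L^2$ and on $H^\sigma$.
\end{lemma}

\begin{proof}
Let $s\in\{0,\sigma\}$. Functions in $\cW+H^\sigma$ are multipliers on $H^s$, so the propagator is bounded. For bounded $z$, the difference $B_N(\cdot-hz)-Q$ is $O(L^a)$ in $L^\infty$ and $O(1)$ in $W^{2,\infty}$. By interpolation its multiplier norm on $H^s$ is $O(L^{a/8})$. Up to an error $O(L^{a/8}\|w\|_{H^s})$, the expression $(Df_N(B_N+v)-Df(Q))w$ is therefore an average of terms $b\,(w(\cdot-hz)-w)$ and of the same terms with $\bar w$, where $\br y^2b\in W^{2,\infty}$. Their $H^s$ norms are
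\[
\lesssim h^{1/2}\|\br y^{-1}w\|_{H^{s+1/2}}+h\|w\|_{H^s}.
\]
Now apply Duhamel's formula and \eqref{smoothing} for $S$.
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Hartree}}

We look for $U_N=B_N+v$. The equation for $v$ has the source $-\mathcal E_N$ and a nonlinearity that is Lipschitz on bounded subsets of $H^\sigma$, uniformly in $N$ and $\tau$. Let $s_k=\tau_N+k$ for $0\leq k\leq K$, where $s_K\in[\tau_0,\tau_0+1)$. If $\tau_0$ is sufficiently negative, the solution map from $s_k$ to $s_{k+1}$ is defined on the ball $\|v\|_{H^\sigma}\leq e^{\eta s_k}$. By \eqref{residual} and Lemma \ref{Lem:Step}, it has the form $M+F_k$ with
\[
\|F_k(0)\|_{H^\sigma}\lesssim e^{\delta(a+1/2)s_k},\qquad\operatorname{Lip}F_k\lesssim e^{a\delta s_k/8}.
\]

Since $P_u(C_c^\infty)$ is dense in the finite dimensional space $X_u$, it equals $X_u$. So there is a linear map $\Xi:X_u\to P_sH^\sigma$ with $(1+\Xi)X_u\subset C_c^\infty$. We solve
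\begin{align*}
v_k={}&\sum_{l<k}M^{k-1-l}P_sF_l(v_l)-\sum_{k\leq l<K}M^{k-1-l}P_uF_l(v_l)\\
&-M^k\,\Xi\sum_{0\leq l<K}M^{-1-l}P_uF_l(v_l).
\end{align*}
By \eqref{dich} and $\eta<\delta(a+\frac12)$, the right side is a contraction of the unit ball of the norm $\max_ke^{-\eta s_k}\|v_k\|_{H^\sigma}$, provided $\tau_0$ is sufficiently negative, independently of $N$. The fixed point satisfies $v_{k+1}=Mv_k+F_k(v_k)$ and $v_0\in(1+\Xi)X_u$. It yields a solution with $\|v(\tau)\|_{H^\sigma}\lesssim e^{\eta\tau}$, which proves (ii).

For (iii), divide $[\tau',\tau]$ at points $r_l$ into intervals of length one, except possibly the last. Then
\[
S_N(\tau,\tau')-S(\tau-\tau')=\sum_lS(\tau-r_{l+1})\big(S_N(r_{l+1},r_l)-S(r_{l+1}-r_l)\big)S_N(r_l,\tau').
\]
We have
\[
\sum_l\Gamma(\tau-r_l)\,e^{a\delta r_l/8}\,\Gamma(r_l-\tau')\lesssim e^{a\delta\tau/8}\,\Gamma(\tau-\tau').
\]
For $\tau_0$ sufficiently negative, Lemma \ref{Lem:Step} and induction on the number of intervals give $\|S_N(\tau,\tau')\|\lesssim\Gamma(\tau-\tau')$, and then \eqref{SN}.

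We turn to (i). The vector $v_0$ is bounded in a fixed finite dimensional subspace of $C_c^\infty$. Hence $\phi_N$ is supported in $|x|\lesssim N^{4\beta}$ and $\|\partial^\alpha\phi_N\|_{L^2}\lesssim N^{\beta|\alpha|}$, which gives \eqref{moments}. Property (a) follows from \eqref{uapp} and scaling. For $m\geq4$ it implies convergence in $H^1\cap L^{2m}$. This gives (b), because the energy per particle is $\|\nabla\phi_N\|_{L^2}^2+c_N\int\bar V_{\phi_N}|\phi_N|^2$. For $m=3$ the $\dot H^1$ and $L^6$ norms are unchanged by \eqref{sim}, and $\int|\nabla B_N|^2+|B_N|^6\lesssim\log R\lesssim\log N$.

It remains to normalize $\phi_N$. Choose $\chi_1\in C_c^\infty(\R^3\setminus\{0\})$ with $0\leq\chi_1\leq1$ and $\chi_1\phi_0\neq0$. Run the construction for $(1+\theta\chi_1)\phi_0$, $|\theta|\leq\frac12$. All bounds and limits are uniform in $\theta$, and the fixed point is continuous in $\theta$. The limiting mass is strictly increasing in $\theta$ and equals $1$ at $\theta=0$. So some $\theta_N\to0$ gives $\|\phi_N\|_{L^2}=1$. \qed

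\section{Quantum Dynamics as a Randomly Kicked Hartree Flow}\label{sec:quantum}

In this section $\phi_N$ is any normalized sequence satisfying \eqref{moments}, and $\psi_N(t)=e^{-itH_N}\phi_N^{\otimes N}$. Put
\[
\Lambda=N^{4m\beta}\leq N^{1/200},
\]
so that $\|V_N\|_{L^\infty}\leq\Lambda$. For a symmetric $k$-body operator $Z$, let
\[
X(Z)=\binom Nk^{-1}\sum_{i_1<\dots<i_k}Z_{i_1\dots i_k},
\]
acting on the bosonic space.

\begin{theorem}\label{Thm:Path}
Let $0=s_0<\dots<s_K\leq1$, with $K\leq2\Lambda$ and $s_{k+1}-s_k\leq1/\Lambda$. There is a random right-continuous path $\phi(t)$ of smooth unit vectors, solving \eqref{Hartree} between the times $s_k$, with the following properties. Set $\phi(0-)=\phi_N$. Outside an event of probability $O(N^{-\infty})$,
\begin{equation}\label{jumps}
\sum_k\|\phi(s_k)-\phi(s_k-)\|_{H^2}\lesssim\Lambda^8N^{-1/2}.
\end{equation}
At each time $s_k$, and for every bounded self-adjoint one-body operator $J$,
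\begin{gather}
\Tr\big|\gamma_N^{(1)}-\E|\phi\rangle\langle\phi|\big|\lesssim\Lambda^6N^{-1},\label{marginal}\\
\big|\E e^{i\br{\phi,J\phi}}-\br{\psi_N,e^{iX(J)}\psi_N}\big|\lesssim\Lambda^3N^{-1/2}\|J\|+O(N^{-\infty}).\label{charfun}
\end{gather}
The constants do not depend on the partition.
\end{theorem}

\subsection{A Short Time Estimate}

Given a unit vector $u$, let $q=1-|u\rangle\langle u|$ and $\cN=\sum_{i=1}^Nq_i$. We count excited particles as in \cite{P}. Call a bounded, symmetric, self-adjoint $m$-body operator $Z$ \emph{flat at $u$} if
\[
\br{w\otimes u^{\otimes(m-1)},Zu^{\otimes m}}=0\quad\text{for all }w\in L^2.
\]
Equivalently, the function $\phi\mapsto\br{\phi^{\otimes m},Z\phi^{\otimes m}}$ on the unit sphere vanishes at $u$ together with its differential.

\begin{lemma}\label{Lem:Count}
If $Z$ is flat at $u$, then $\mathbf 1_{\cN=n'}X(Z)\mathbf 1_{\cN=n}$ vanishes for $|n-n'|>m$ and has norm $\lesssim\|Z\|(n+1)/N$ otherwise.
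\end{lemma}

\begin{proof}
The first claim is clear. Let $\Pi_k$ project onto the states in which exactly $k$ of the first $m$ particles are orthogonal to $u$. Flatness says that $\Pi_kZ\Pi_l=0$ for $k+l\leq1$. For symmetric $\psi,\psi'$ we thus have $\br{\psi',X(Z)\psi}=\sum_{k+l\geq2}\br{\Pi_k\psi',Z\Pi_l\psi}$. If $\cN\psi=n\psi$, symmetry gives $\|\Pi_l\psi\|\lesssim(n/N)^{l/2}\|\psi\|$, and likewise for $\psi'$.
\end{proof}

For unit vectors put $d(\chi,\phi)=(1-|\br{\chi,\phi}|^2)^{1/2}$. The next lemma rests on an exponential moment bound for $\cN$; see \cite{GRD} for such bounds in mean-field dynamics.

\begin{lemma}\label{Lem:Overlap}
There are $c,C>0$ such that, for all unit vectors $\chi,\phi$ and $0\leq t\leq1/\Lambda$,
\[
|\br{\chi^{\otimes N},e^{-itH_N}\phi^{\otimes N}}|\leq Ce^{-cNd(\chi,\Phi_t\phi)^2}.
\]
\end{lemma}

\begin{proof}
Define $\cN$ with $u=\Phi_t\phi$. Up to a scalar,
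\[
H_N=\sum_{i=1}^N\big(-\Delta+mc_N\bar V_u\big)_i+Nc_NX(Z),
\]
where $Z=V_N-\sum_{i\leq m}\bar V_u(x_i)+(m-1)\br{u,\bar V_uu}$. This $Z$ is flat at $u$ and $\|Z\|\lesssim\Lambda$. The one-body part of $H_N$ transports $\cN$ exactly. Taking expectations in $e^{-itH_N}\phi^{\otimes N}$, we get for $0<\theta(t)\leq1$
\begin{align*}
\frac d{dt}\br{e^{\theta\cN}}&=\theta'\br{\cN e^{\theta\cN}}+iNc_N\br{[X(Z),e^{\theta\cN}]}\\
&\leq\theta'\br{\cN e^{\theta\cN}}+C_1\Lambda\theta\br{(\cN+1)e^{\theta\cN}},
\end{align*}
by Lemma \ref{Lem:Count}. With $\theta=e^{-C_1\Lambda t}$, this gives $\br{e^{\theta_0\cN}}\lesssim1$ for $\theta_0=e^{-C_1}$. Conclude by Cauchy--Schwarz and the identity
\[
\|e^{-\theta_0\cN/2}\chi^{\otimes N}\|^2=\big(1-(1-e^{-\theta_0})d(\chi,u)^2\big)^N.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{Thm:Path}}

\subsubsection{Reduction to Finite Dimensions}
The part of the interaction containing $x_1$ has $x_1$-derivatives of order $n\geq1$ bounded by $C_nN^{3m\beta n}$. For $P=x_1^\alpha\partial_{x_1}^{\alpha'}$ we have $\frac d{dt}\|P\psi_N\|\leq\|[H_N,P]\psi_N\|$. Commuting with the interaction lowers $|\alpha'|$. Commuting with the Laplacian lowers $|\alpha|$ without raising $|\alpha|+|\alpha'|$. By induction on $|\alpha|+|\alpha'|$ and then on $|\alpha|$, \eqref{moments} holds for $\psi_N(t)$ in the variable $x_1$, for $0\leq t\leq1$.

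Let $E$ be the spectral subspace $\{-\Delta+|x|^2\leq\Lambda^2\}$ of $L^2(\R^3)$. Its dimension is $D\lesssim\Lambda^6$. Let $\bP$ project onto the symmetric tensor power $E^{\otimes_sN}$, whose dimension is $D_N\leq(N+1)^D$. The moment bounds imply
\begin{equation}\label{trunc}
\|(1-\bP)\psi_N(t)\|=O(N^{-\infty}).
\end{equation}
The same commutator argument for \eqref{Hartree} gives $\|\Phi_t\phi\|_{H^n}\lesssim_n\Lambda^n$ for unit vectors $\phi\in E$ and $0\leq t\leq1$.

\subsubsection{The de Finetti Measure}
Let $d\phi$ be the uniform probability measure on the unit sphere of $E$, and set
\[
(\cT\psi)(\phi)=D_N^{1/2}\br{\phi^{\otimes N},\psi},\qquad d\mu_t=\frac{|\cT\psi_N(t)|^2}{\|\bP\psi_N(t)\|^2}\,d\phi.
\]
By Schur's lemma $\cT^*\cT=\bP$, so $\mu_t$ is a probability measure. The finite dimensional quantum de Finetti theorem \cite{CKMR,LNR} states that the $k$-particle marginal of a unit vector $\psi\in E^{\otimes_sN}$ differs from $\int|\phi\rangle\langle\phi|^{\otimes k}|\cT\psi|^2d\phi$ by at most $4kD/N$ in trace norm. Together with \eqref{trunc}, this proves \eqref{marginal} whenever $\phi$ has law $\mu_t$ modulo phase.

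For \eqref{charfun}, write $X=X(J)$, and let $F$ be multiplication by $\br{\phi,J\phi}$. Up to errors $O(\|J\|^kD/N)$ in operator norm, the cases $k=1,2$ of the theorem give
\[
\cT^*F\cT=\bP X\bP,\qquad\cT^*F^2\cT=\bP X(J\otimes J)\bP.
\]
The last operator differs by $O(\|J\|^2/N)$ from both $\bP X^2\bP$ and $(\bP X\bP)^2$. Expanding the squares, we find
\[
\|F\cT-\cT X\bP\|^2\lesssim\|J\|^2D/N,\qquad\|\bP X(1-\bP)\|^2\lesssim\|J\|^2/N.
\]
Hence $\|e^{iF}\cT-\cT e^{iX}\|\leq\|F\cT-\cT X\|\lesssim\|J\|(D/N)^{1/2}$, and \eqref{charfun} follows.

\subsubsection{The Coupling}
Let $\rho=\Lambda^4N^{-1/2}$ and $t=s_{k+1}-s_k$. Given a closed subset $\Omega$ of the sphere of $E$, let $\Omega'$ consist of the $\chi$ in that sphere with $d(\chi,\Phi_t\phi)\leq\rho$ for some $\phi\in\Omega$. By Lemma \ref{Lem:Overlap}, the integral kernel of $(1-\mathbf 1_{\Omega'})\cT e^{-itH_N}\cT^*\mathbf 1_\Omega$ is bounded by
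\[
C(N+1)^De^{-c\Lambda^8}=O(N^{-\infty}).
\]
Now write
\[
\psi_N(s_k)=\cT^*\mathbf 1_\Omega\cT\psi_N(s_k)+\cT^*(1-\mathbf 1_\Omega)\cT\psi_N(s_k)+O(N^{-\infty})
\]
and apply the contraction $(1-\mathbf 1_{\Omega'})\cT e^{-itH_N}$. Uniformly in $\Omega$, we obtain
\[
\mu_{s_k}(\Omega)\leq\mu_{s_{k+1}}(\Omega')+O(N^{-\infty}).
\]

Strassen's theorem \cite[Theorem 11]{S} says the following. Suppose a closed relation on a compact metric space satisfies $\mu(\Omega)\leq\mu'(\Omega')+\epsilon$ for every closed $\Omega$ and its image $\Omega'$. Then some coupling of the probability measures $\mu,\mu'$ gives the relation mass at least $1-\epsilon$. We apply this for each $k$ and glue the couplings into a Markov chain $\phi^{(k)}$ with marginals $\mu_{s_k}$. Also $\mu_0\{d(\phi,\phi_N)>\rho\}\lesssim D_Ne^{-N\rho^2}=O(N^{-\infty})$.

Let $\phi(s_k)$ be $\phi^{(k)}$ multiplied by a phase, chosen recursively so that $\br{\phi(s_k-),\phi(s_k)}\geq0$, and let $\phi$ follow $\Phi_t$ in between. Outside an event of probability $O(N^{-\infty})$, every jump has $L^2$ norm at most $2\rho$. Its $H^n$ norm is $O(\Lambda^n)$. For large $n$, its $H^2$ norm is therefore $\lesssim\rho^{1-2/n}\Lambda^2\leq\Lambda^3\rho$. Summing over $k$ gives \eqref{jumps}. \qed

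\subsection{The Law of Linear Observables}

Let $u(t)=\Phi_t\phi_N$ and $q_t=1-|u(t)\rangle\langle u(t)|$. We call $\ell_t\in L^2$ an \emph{adjoint solution} if $\re\br{\ell_t,w(t)}$ is constant for every solution $w$ of \eqref{Hartree} linearized at $u$. Note that $iu$ is one such $w$.

\begin{proposition}\label{Prop:Linear}
Let $\ell_t$ be an adjoint solution with $\re\br{\ell_t,iu(t)}=0$, and put $J_t=|q_t\ell_t\rangle\langle u(t)|+|u(t)\rangle\langle q_t\ell_t|$. Then
\begin{multline*}
\Big|\br{\psi_N(t),e^{iX(J_t)}\psi_N(t)}-\cos^N\Big(\frac{\|q_0\ell_0\|}N\Big)\Big|\\
\lesssim\Lambda\int_0^t\|\ell_s\|\Big(\Tr q_s\gamma_N^{(1)}(s)+\frac1N+\frac{\|\ell_s\|^2}{N^2}\Big)ds.
\end{multline*}
\end{proposition}

\begin{proof}
In the state $\phi_N$ the observable $J_0$ takes the values $\pm\|q_0\ell_0\|$ with equal probability. So the left side vanishes at $t=0$.

The Hartree nonlinearity and its derivative are $O(\Lambda)$ on the unit sphere of $L^2$. Hence $\dot J=\partial_tJ_t+i[-\Delta,J_t]$, defined in the interaction picture, has norm $\lesssim\Lambda\|\ell_t\|$. We compute
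\[
\partial_tX(J_t)+i[H_N,X(J_t)]=X(Z),\qquad Z=\frac1m\sum_{l\leq m}\dot J_l+ic_N\Big[V_N,\sum_{l\leq m}(J_t)_l\Big],
\]
with $\|Z\|\lesssim\Lambda\|\ell_t\|$.

We claim that $Z$ is flat at $u(t)$. For a unit vector $\phi$, the number $\br{\phi^{\otimes m},Z\phi^{\otimes m}}$ is the time derivative of $\br{\phi,J_t\phi}$ along the Hartree flow. On $u$, the function $\br{\phi,J_t\phi}$ vanishes identically. Its variation along a linearized solution $w$ tangent to the sphere is $2\re\br{q_t\ell_t,w}$. Since $\br{\ell_t,u}$ is real and $\re\br{u,w}=0$, this equals $2\re\br{\ell_t,w}$, which is constant in time. The claim follows.

With $X=X(J_t)$, we have
\[
\frac d{dt}\br{\psi_N,e^{iX}\psi_N}=i\int_0^1\br{e^{-i\theta X}\psi_N,X(Z)e^{i(1-\theta)X}\psi_N}\,d\theta.
\]
Lemma \ref{Lem:Count} gives
\[
|\br{\psi',X(Z)\psi}|\lesssim\|Z\|N^{-1}\|(\cN+1)^{1/2}\psi'\|\,\|(\cN+1)^{1/2}\psi\|.
\]
Finally, $e^{i\theta X}=(e^{i\theta J_t/N})^{\otimes N}$, so for $|\theta|\leq1$,
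\[
N^{-1}\|\cN^{1/2}e^{i\theta X}\psi_N\|^2\leq2\Tr q_t\gamma_N^{(1)}+2\|\ell_t\|^2/N^2.\qedhere
\]
\end{proof}

\section{Amplification of the Quantum Fluctuations}\label{sec:amplification}

We now prove Theorem \ref{Thm:Main}(c) for the $\phi_N$ of Theorem \ref{Thm:Hartree}. Shift the origin of time so that $\psi_N(t_N)=\phi_N^{\otimes N}$. Fix a small $t>0$, and let $\tau\leq\tau_0$ be the similarity time of $t+t_N$. It converges as $N\to\infty$, and
\begin{equation}\label{size}
e^{(\delta s_c+\lambda)\tau}\sim t^{\kappa/2}.
\end{equation}
Below, $o(1)$ refers to $N\to\infty$ with $t$ fixed. We write $o_\tau(1)$ for quantities that tend to zero as $\tau\to-\infty$, uniformly in $N$.

The halfway time is $\tau_*=\tau_N/2$. By \eqref{tauN} and \eqref{scales},
\begin{equation}\label{half}
e^{-\delta s_c\tau_N}(1-\tau_N)^j\leq\Lambda,\qquad N^{-1/4}\leq e^{\lambda\tau_*}\leq\Lambda N^{-1/4}.
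\end{equation}
Take the random path $\phi$ of Theorem \ref{Thm:Path} for a partition containing the physical times of $\tau_*$ and $\tau$. Let $w$ be the profile of $\phi-u_N$. All pathwise statements below are made on the event \eqref{jumps}, whose complement contributes $O(N^{-\infty})$ to the bounded expectations that we take.

The jumps of $w$ have total $H^\sigma$ norm $\lesssim\Lambda^8\varepsilon_N$. By Theorem \ref{Thm:Hartree}(ii), the nonlinear part of the equation for $w$ is $O(\|w\|_{H^\sigma}^2)$ as long as $\|w\|_{H^\sigma}\leq1$. Under this condition, Duhamel's formula and \eqref{SN} give, for $s'\leq s$,
\begin{equation}\label{Duhamel}
\|w(s)-S_N(s,s')w(s')\|_{H^\sigma}\lesssim\Lambda^8\varepsilon_N\Gamma(s-s')+\int_{s'}^s\Gamma(s-r)\|w(r)\|_{H^\sigma}^2dr.
\end{equation}

\subsection{The Gaussian Stage}

We first apply \eqref{Duhamel} from $s'=\tau_N$, where $\|w\|_{H^\sigma}\lesssim\Lambda^8\varepsilon_N$. We have $\int_{-\infty}^s\Gamma(s-r)e^{2\lambda r}dr\lesssim e^{2\lambda s}$ and $\Lambda^8e^{\lambda\tau_*}\to0$. So \eqref{scales} and a bootstrap give
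\begin{equation}\label{stage1}
\|w(s)\|_{H^\sigma}\lesssim\Lambda^8e^{\lambda s},\qquad\tau_N\leq s\leq\tau_*.
\end{equation}
Any given time can be included in the partition. Hence \eqref{marginal} and \eqref{stage1} imply, at every similarity time $s\in[\tau_N,\tau_*]$,
\begin{equation}\label{depletion1}
1-\br{u_N,\gamma_N^{(1)}u_N}\lesssim\Lambda^{16}e^{2\lambda s}.
\end{equation}

The factor $\Lambda^8$ in \eqref{stage1} is an overestimate, which the next lemma removes in each fixed direction. For $s\geq\tau_*$ put
\[
w^{\rm lin}(s)=S_N(s,\tau_*)w(\tau_*).
\]
Let $q(s)$ project onto the complex orthogonal complement of $U_N(s)$ in $L^2$. Adjoints are taken with respect to $\re\br{\cdot,\cdot}$.

\begin{lemma}\label{Lem:CLT}
Let $s\in[\tau_*,\tau]$, let $\ell=q(s)\ell$ satisfy $\|\ell\|_{L^2}\lesssim1$, and put $\xi=e^{-\lambda s}\re\br{\ell,w^{\rm lin}(s)}$. Then, uniformly for $\theta$ in bounded sets,
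\begin{equation}\label{CLT}
\E e^{i\theta\xi}=e^{-\varsigma^2\theta^2/2}+O(N^{-1/8}),
\end{equation}
where
\[
\varsigma=\tfrac12\varepsilon_Ne^{-\lambda s}\|q(\tau_N)S_N(s,\tau_N)^*\ell\|_{L^2}\lesssim1.
\]
Moreover, $\PP(|\xi|>R)\lesssim R^{-4}+N^{-1/8}$ for $R\geq1$.
\end{lemma}

\begin{proof}
For $r\in[\tau_N,\tau_*]$, with physical time $t'$, define $\ell_{t'}$ by requiring
\[
2\re\br{\ell_{t'},\tilde v}=\theta e^{-\lambda s}\re\br{\ell,S_N(s,r)v}
\]
for every $\tilde v\in L^2$ with profile $v$. This is an adjoint solution. It satisfies $\re\br{\ell_{t'},iu_N}=0$ because $\ell\perp U_N(s)$. By \eqref{SN} and \eqref{half},
\[
\|\ell_{t'}\|\lesssim e^{-\delta s_cr}e^{-\lambda s}\Gamma(s-r)\lesssim\Lambda e^{-\lambda r}.
\]
At the initial time, the part of $\ell_{t_N}$ orthogonal to $\phi_N$ has norm $|\theta|\varsigma\sqrt N$. The bound $\varsigma\lesssim1$ follows from \eqref{SN} and \eqref{scales}.

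We apply Proposition \ref{Prop:Linear} up to the time $\tau_*$. Its main term is $e^{-\varsigma^2\theta^2/2}+O(N^{-1})$. By \eqref{depletion1} and $e^{\lambda r}\geq N^{-1/2}$, its error is $\lesssim\Lambda^{18}e^{\lambda\tau_*}$. Passing to the random path by \eqref{charfun} costs $\Lambda^4N^{-1/2}e^{-\lambda\tau_*}$. Finally, $\re\br{u_N,\phi-u_N}=-\frac12\|\phi-u_N\|^2$, so at the time $\tau_*$
\[
\br{\phi,J_{t'}\phi}=2\re\br{\ell_{t'},\phi-u_N}+O\big(\|\ell_{t'}\|\|\phi-u_N\|^2\big)=\theta\xi+O(\Lambda^{17}e^{\lambda\tau_*}).
\]
By \eqref{half}, all three errors are $\lesssim\Lambda^{19}N^{-1/4}\leq N^{-1/8}$. This proves \eqref{CLT}.

For the tail bound, use
\[
\mathbf 1_{|\xi|>R}\lesssim R\int_0^{1/R}(1-\cos\theta\xi)^2d\theta.
\]
The integrand is a combination of $1$, $\cos\theta\xi$, and $\cos2\theta\xi$. By \eqref{CLT}, its expectation is $O(\theta^4+N^{-1/8})$.
\end{proof}

\subsection{The Macroscopic Stage}

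The unit vector $e^{\delta s_cs}U_N(s)$ has $L^\infty$ norm $O(e^{\delta s_cs})$. Therefore
\begin{equation}\label{weak}
\sup_{\tau_N\leq s\leq\tau}\|(1-q(s))e\|_{L^2}=o_\tau(1),
\end{equation}
uniformly for $e$ in a compact subset of $L^2$. Let $\nu=3\lambda/4$, which exceeds $\eta$, and define the random variable
\[
Y=\sup_{\tau_*\leq s\leq\tau}e^{\nu(\tau-s)}\|w^{\rm lin}(s)\|_{H^\sigma}.
\]

\begin{lemma}\label{Lem:Macro}
If $t$ is small enough, then uniformly in $R\geq1$,
\begin{equation}\label{tail}
\PP(Y>Re^{\lambda\tau})\lesssim R^{-4}+o(1).
\end{equation}
There is $c_0>0$, independent of $t$, such that on $\{Y\leq c_0\}$
\begin{equation}\label{nonlinear}
\|w(\tau)-w^{\rm lin}(\tau)\|_{H^\sigma}\lesssim Y^2+o(1).
\end{equation}
\end{lemma}

\begin{proof}
Let $w_k=w^{\rm lin}(\tau-k)$ for $0\leq k\leq K$, where $\tau-K\in[\tau_*,\tau_*+1)$. Then $K\lesssim\log N$. By \eqref{stage1} and \eqref{half},
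\begin{equation}\label{start}
e^{\nu(\tau-\tau_*)}\|w(\tau_*)\|_{H^\sigma}\lesssim\Lambda^9N^{-1/16}=o(1).
\end{equation}
Thus $Y\lesssim\max_ke^{\nu k}\|w_k\|_{H^\sigma}+o(1)$.

By \eqref{SN}, $w_{k-1}=Mw_k$ up to an error of norm $o_\tau(1)\|w_k\|_{H^\sigma}$. Hence \eqref{dich} gives
\[
\|P_sw_k\|_{H^\sigma}\lesssim e^{\eta(K-k)}\|w_K\|_{H^\sigma}+o_\tau(1)\sum_{l>k}e^{\eta(l-k)}\|w_l\|_{H^\sigma}.
\]
Write $P_u=\sum_ie_i\re\br{e_i^*,\cdot}$, a finite sum with $e_i\in X_u$ and $e_i^*\in L^2$. Let $\xi_{k,i}$ be the variable of Lemma \ref{Lem:CLT} for $s=\tau-k$ and $\ell=q(s)e_i^*$. By \eqref{weak},
\[
\|P_uw_k\|_{H^\sigma}\lesssim e^{\lambda(\tau-k)}\max_i|\xi_{k,i}|+o_\tau(1)\|w_k\|_{H^\sigma}.
\]
We multiply both bounds by $e^{\nu k}$, use $\nu>\eta$ and \eqref{start}, and absorb the terms $o_\tau(1)Y$. The result is
\[
Y\lesssim e^{\lambda\tau}\max_{k,i}e^{-\lambda k/4}|\xi_{k,i}|+o(1).
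\]
Summing the tail bound of Lemma \ref{Lem:CLT} over $k$ and $i$ proves \eqref{tail}.

For \eqref{nonlinear}, apply \eqref{Duhamel} with $s'=\tau_*$ and multiply by $e^{\nu(\tau-s)}$. The jumps contribute
\[
\lesssim\Lambda^8\varepsilon_N\Gamma(-\tau_*)=\Lambda^8\varepsilon_N\Gamma(\tau_*-\tau_N)\leq\Lambda^8e^{\lambda\tau_*}=o(1).
\]
Since $2\nu>\lambda$, we have $\int_{-\infty}^s\Gamma(s-r)e^{2\nu(r-\tau)}dr\lesssim e^{2\nu(s-\tau)}$. So the running supremum $Y'$ of $e^{\nu(\tau-s)}\|w(s)-w^{\rm lin}(s)\|_{H^\sigma}$ satisfies $Y'\lesssim(Y+Y')^2+o(1)$. It starts from zero and has only jumps of size $o(1)$. If $Y\leq c_0$ with $c_0$ small, a bootstrap gives $Y'\lesssim Y^2+o(1)$.
\end{proof}

\subsection{Concluding the Proof of Theorem \ref{Thm:Main}}

Everything below is evaluated at the similarity time $\tau$, and $L=e^{\delta\tau}$. The middle inequality in \eqref{frag} holds because $n_1^N+n_2^N\leq1$.

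\subsubsection{The Upper Bound}
Integrating \eqref{tail}, we get $\E[Y^2;Y\leq c_0]\lesssim e^{2\lambda\tau}+o(1)$. Also $\PP(Y>c_0)\lesssim e^{4\lambda\tau}+o(1)$. By \eqref{marginal} and \eqref{nonlinear},
\[
1-n_1^N\leq\E\,d(\phi,u_N)^2+o(1)\lesssim L^{2s_c}e^{2\lambda\tau}+e^{4\lambda\tau}+o(1).
\]
Since $\lambda\geq\delta s_c$, \eqref{size} shows that the right side is $\lesssim t^\kappa+o(1)$.

\subsubsection{The Lower Bound}
By \eqref{growth} there is an $L^2$-normalized $e\in X_u$ such that $e'=S(\tau-\tau_N)e\in X_u$ has $\|e'\|_{L^2}\gtrsim\Gamma(\tau-\tau_N)$. Let $\ell=q(\tau)e'/\|q(\tau)e'\|_{L^2}$. By \eqref{SN} and \eqref{weak},
\begin{align*}
\|q(\tau_N)S_N(\tau,\tau_N)^*\ell\|_{L^2}&\geq\re\br{\ell,S_N(\tau,\tau_N)q(\tau_N)e}\\
&\geq\|e'\|_{L^2}-o_\tau(1)\Gamma(\tau-\tau_N).
\end{align*}
By \eqref{scales}, $\varepsilon_Ne^{-\lambda\tau}\Gamma(\tau-\tau_N)\to1$. So, for small $t$ and large $N$, the number $\varsigma$ in Lemma \ref{Lem:CLT} lies between two positive constants independent of $t$. L\'evy's continuity theorem, applied along subsequences, gives $c_1>0$ independent of $t$ with
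\[
\liminf_{N\to\infty}\PP\big(\pm\re\br{\ell,w^{\rm lin}(\tau)}\geq c_1e^{\lambda\tau}\big)\geq\tfrac13.
\]
By \eqref{tail}, fix $R$ with $\limsup_N\PP(Y>Re^{\lambda\tau})\leq\frac1{12}$. Intersecting with $\{Y\leq Re^{\lambda\tau}\}$, we obtain two events $\Omega_\pm$, each of probability at least $\frac16$ for large $N$.

Let $\hat\ell$ be the function with profile $L^{-s_c}\ell$. It is a unit vector orthogonal to $u_N$. If $t$ is small, then $Re^{\lambda\tau}\leq c_0$, and on $\Omega_\pm$ the estimate \eqref{nonlinear} gives, for large $N$,
\[
\br{u_N,\phi}=1+O(RL^{s_c}e^{\lambda\tau}),\qquad\br{\hat\ell,\phi}=L^{s_c}\big(\br{\ell,w^{\rm lin}(\tau)}+O(R^2e^{2\lambda\tau})\big).
\]
Put $z=\br{\hat\ell,\phi}/\br{u_N,\phi}$. We choose $T$ so small that, for $t\leq T$ and large $N$,
\[
|\br{u_N,\phi}|\geq\tfrac12,\qquad|z|\leq\tfrac12,\qquad\pm\re z\geq\tfrac12c_1L^{s_c}e^{\lambda\tau}\quad\text{on }\Omega_\pm.
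\]

Let $\chi=\bar\alpha_1u_N+\bar\alpha_2\hat\ell$ be a unit vector. Then $|\br{\chi,\phi}|\geq\frac12|\alpha_1+\alpha_2z|$ on $\Omega_\pm$. If $|\alpha_2|\leq\frac12$, this is at least $\frac14$. If $|\alpha_2|>\frac12$, it is at least $\frac18c_1L^{s_c}e^{\lambda\tau}$ on the event whose sign agrees with that of $\re(\alpha_1/\alpha_2)$. In both cases \eqref{marginal} and \eqref{size} yield
\[
\br{\chi,\gamma_N^{(1)}\chi}=\E|\br{\chi,\phi}|^2+o(1)\geq ct^\kappa-o(1),
\]
uniformly on the unit sphere of a two dimensional space. By the min-max principle, $\liminf_Nn_2^N(t)\geq ct^\kappa$. This completes the proof of Theorem \ref{Thm:Main}. \qed

\appendix
\section{The Radial Profile Equation}\label{app}

We prove Lemma \ref{Lem:ODE}, with $b_0=1$. For $\delta=0$, \eqref{ODE} is a nonlinear Helmholtz equation of the type studied in \cite{MMP}. Local existence, regularity at the origin, and continuous dependence on $(A,\delta)$ follow from the integral equation
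\[
Q(r)=A+\int_0^rs\Big(1-\frac sr\Big)\big(f(Q)-Q+i\delta(aQ+sQ')\big)ds.
\]

\subsection{The Case $\delta=0$}
The energy $(Q_0')^2+Q_0^2-\frac2{p+1}Q_0^{p+1}$ has derivative $-4(Q_0')^2/r$. So $Q_0$ is global, $|Q_0|\leq A$, $|Q_0'|\leq1$, and $\int_1^\infty(Q_0')^2dr/r<\infty$. Choose $r_n\to\infty$ with $\int_{r_n}^{r_n+1}(Q_0')^2\to0$. A subsequence of $Q_0(r_n+\cdot)$ converges in $C^1([0,1])$ to an equilibrium in $[-A,A]$, which must be zero. Hence the energy tends to zero, and so does $Q_0$.

For $z=rQ_0$, the quantity $I=(z')^2+z^2-\frac2{p+1}Q_0^{p-1}z^2$ satisfies
\[
I\geq(z')^2+\tfrac23z^2,\qquad I'=\frac{2(p-1)}{p+1}\,\frac{Q_0^{p-1}z^2}r\leq\frac{3Q_0^{p-1}}rI.
\]
Since $Q_0\to0$, we first get $I\lesssim r$, so that $Q_0=O(r^{-1/2})$. Inserting this bound shows that $I$ is bounded. Thus $z$ and $z'$ are bounded.

\subsection{Uniform Decay}
Let $0\leq\delta\leq1$, $k=(1+\delta^2r^2/4)^{1/2}$, and $Z=re^{-i\delta r^2/4}Q$. Then
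\[
Z''+(k^2+\omega)Z=0,\qquad\omega=i\delta s_c-|Q|^{p-1}.
\]
Put $b=k'/k^2$. It satisfies $0\leq b\leq\delta/2$, $\int b\leq1$, and $\int|b'|\leq\delta$. Define
\[
I_0=|Z'|^2/k+k|Z|^2,\qquad I_1=I_0+b\re(\bar ZZ').
\]
Then $2|Z||Z'|\leq I_0\leq(1+b)I_1$, and
\begin{align*}
I_1'&=-\frac2k\re(\omega Z\bar Z')+b'\re(\bar ZZ')+b|Q|^{p-1}|Z|^2\\
&\leq\Big(\frac{\delta s_c}k+C\big(|Q|^{p-1}+|b'|+b\big)\Big)I_1.
\end{align*}
Moreover, $\int_0^r\delta/k\leq2\log(2k)$.

Fix $r_0\geq2$. If $\delta$ is small depending on $r_0$, the case $\delta=0$ bounds $I_1(r_0)$ by a constant independent of $r_0$. As long as $\int_{r_0}^r|Q|^{p-1}\leq1$, we obtain $I_1(r)\lesssim k^{2s_c}$, and hence
\[
|Q(r)|\leq C_2k^{s_c-1/2}r^{-1}=C_2k^{1-a}r^{-1}\leq C_2r^{-a},
\]
with $C_2$ independent of $r_0$ and $\delta$. This gives $\int_{r_0}^r|Q|^{p-1}\leq C_2^{p-1}/r_0$, and the bootstrap closes for large $r_0$. So $Q$ is global and $|Q|\lesssim\br r^{-a}$ uniformly for small $\delta$.

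\subsection{Asymptotics}
Now fix a small $\delta>0$, and let $r\geq1$. The function $g=Q'+\zeta Q/r$ solves
\[
g'=\Big(i\delta r+\frac{\zeta-2}r\Big)g+F,\qquad F=f(Q)-\frac{\zeta(\zeta-1)}{r^2}Q.
\]
Here $|F|\lesssim r^{-a-2}$ and $|F'|\lesssim r^{-2}|g|+r^{-a-3}$. Thus $\tilde g=g+F/(i\delta r)$ solves the same equation with $F$ replaced by $O(r^{-3}|\tilde g|+r^{-a-4})$. Gr\"onwall's inequality for $r^{2-a}|\tilde g|$ gives $|g|\lesssim r^{a-2}$. Since $a\leq\frac12$, we get $|Q'|\lesssim r^{-a-1}$ and $|Q''|\lesssim r^{a-1}$. Hence $Q\in\cW$. Furthermore,
\[
\Big(r^\zeta Q-\frac{r^{\zeta-1}g}{i\delta}\Big)'=O\big(r^{a-2}|g|+r^{a-1}|F|\big)=O(r^{-3}).
\]
So there is $c_*$ such that $\tilde Q=Q-c_*r^{-\zeta}$ obeys
\[
|\tilde Q|\lesssim r^{-a-2},\qquad|\tilde Q'|=|g-\zeta\tilde Q/r|\lesssim r^{a-2},\qquad|\tilde Q''|\lesssim r^{a-1}.
\]

The dyadic piece of $\tilde Q$ at $|y|\sim R\geq1$ has $L^2$, $H^1$, and $H^2$ norms $O(R^{-a-1/2})$, $O(R^{1-s_c})$, and $O(R^{2-s_c})$. By interpolation these pieces are summable in $H^s$ for $s<s_c$. Near the origin $Q$ is $C^2$, and the piece of $|y|^{-\zeta}$ at $|y|\sim R\leq1$ has $H^s$ norm $O(R^{s_c-s})$. Thus $\tilde Q\in H^s$.

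Finally, \eqref{ODE} implies
\[
r^2\im(\bar QQ')-\frac\delta2r^3|Q|^2=-\delta s_c\int_0^r|Q|^2s^2ds.
\]
If $c_*=0$, the left side would tend to zero as $r\to\infty$, which is impossible. \qed

\end{document}
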